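\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\dA}{\mathbb{A}}
\newcommand{\dC}{\mathbb{C}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dQ}{\mathbb{Q}}
\newcommand{\dZ}{\mathbb{Z}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introtheorem}{Theorem}
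\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[Semi-abelian schemes over regular bases]{Semi-abelian schemes over regular bases: purity and the Faltings--Chai extension theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Faltings and Chai asserted that an abelian scheme on the complement of a normal crossings divisor in a regular scheme extends to a semi-abelian scheme once it does so in codimension one. This fails in mixed characteristic, and the corrected version of Vasiu and Zink concerns the case of an empty divisor. We prove the extension theorem for every normal crossings divisor under the hypotheses of Vasiu and Zink, in particular on smooth schemes over a discrete valuation ring of absolute ramification index $e\leq p-1$. This bound is sharp. Over a complete regular local ring with algebraically closed residue field, we show that the theorem holds exactly when it holds for the empty divisor. On the same bases we prove that semi-abelian schemes with abelian generic fiber extend across every closed subset of codimension at least three, with no condition on the locus of degeneration. As an application we obtain an integral form of Borel's extension theorem.
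\end{abstract}

\maketitle

\centerline{MSC(2020) 14K15, 14D06, 11G10, 14G35}

\section{Introduction}

This paper concerns the problem of extending an abelian variety $A$, given over the function field $F$ of a regular scheme $S$, to a semi-abelian scheme over $S$. The field $F$ has characteristic zero, while the residue characteristics of $S$ are arbitrary. We determine the range of validity of the extension theorem of Faltings and Chai in terms of the corresponding statement for abelian schemes. We also show that, within this range, the existence of an extension is decided in codimension two.

Let us recall what is known. If $\dim S=1$, Grothendieck's criterion says that $A$ extends if and only if the inertia groups act unipotently on its Tate module \cite[Exp.\ IX]{SGA7}. In higher dimension, let $D\subseteq S$ be a normal crossings divisor, and suppose that $A$ has good reduction outside $D$ and semi-abelian reduction at the generic points of $D$. According to \cite[Thm.\ V.6.7]{FC}, $A$ then extends to a semi-abelian scheme over $S$. This is correct for schemes over $\dQ$. In mixed characteristic it is false already for $D=\emptyset$, by the example of Raynaud, Ogus and Gabber \cite[\S 6]{dJO}; see \cite{VZ,Ga} for further examples. The analogous statement for stable curves holds without restriction, by de Jong and Oort \cite{dJO}.

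The case $D=\emptyset$ was repaired by Vasiu and Zink \cite{VZ}, who proved it under a bound on the ramification of $S$. Gabber and Vasiu \cite{GV} did the same for $p$-divisible groups. To our knowledge the case of degenerating abelian varieties has remained open in mixed characteristic, even for smooth schemes over $\dZ_p$.

To state our results, call a complete regular local ring with algebraically closed residue field \emph{healthy} if every abelian variety over its fraction field with good reduction in codimension one extends to an abelian scheme. Call $S$ \emph{formally healthy} if the strict completions of its local rings are healthy, see Definition~\ref{d:healthy}. By the work just quoted and by \cite{Gr}, this includes
\begin{itemize}
\item regular schemes over $\dQ$,
\item smooth schemes over a discrete valuation ring of mixed characteristic $(0,p)$ and absolute ramification index $e\leq p-1$,
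\item regular schemes with $p\notin\fm_s^p$ at each point $s$ of residue characteristic $p>0$,
\item semistable schemes over $\dZ_p$ whose special fiber has at most $2p-3$ branches at each point.
\end{itemize}
Our first result is proved in Theorem~\ref{t:nc}.

\begin{introtheorem}\label{t:A}
Let $S$ be a formally healthy regular scheme and $D\subseteq S$ a normal crossings divisor. Let $A$ be an abelian variety over $F$ with good reduction at the codimension one points outside $D$ and semi-abelian reduction at the generic points of $D$. Then $A$ extends uniquely to a semi-abelian scheme over $S$, which is an abelian scheme over $S\setminus D$.

If $S$ is the spectrum of any complete regular local ring $R$ with algebraically closed residue field, then this conclusion holds for all such $A$ if and only if $R$ is healthy.
\end{introtheorem}

The divisor $D$ may have both horizontal and vertical components. The bound $e\leq p-1$ cannot be improved, see Example~\ref{e:ramification}. We do not add to the list of rings known to be healthy. The point of Theorem~\ref{t:A} is that degenerations impose no further condition.

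Some hypothesis on the shape of $D$ is needed in codimension two, even for elliptic curves over $\dC$. From codimension three on, none is needed. We show in Theorem~\ref{t:codim3}:

\begin{introtheorem}\label{t:B}
Let $S$ be a formally healthy regular scheme and $W\subseteq S$ a closed subset of codimension at least three. Every semi-abelian scheme over $S\setminus W$ with abelian generic fiber extends uniquely to a semi-abelian scheme over $S$.
\end{introtheorem}

This goes beyond the assertion of Faltings and Chai, and appears to be new also for complex varieties. It implies that in Theorem~\ref{t:A} the divisor $D$ only has to have normal crossings outside a subset of codimension three in $S$.

Both theorems are deduced from a local statement in which the ramification plays no role. We say that $A$ has \emph{square-zero monodromy} if $(\sigma-1)(\sigma'-1)=0$ on its $\ell$-adic Tate module for all $\sigma,\sigma'\in\Gal(\overline F/F)$. Under this condition we construct Raynaud uniformization data for $A$ over $F$, without knowing that a semi-abelian extension exists. Their abelian part is the only obstruction, see Theorem~\ref{t:local}:

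\begin{introtheorem}\label{t:C}
Let $R$ be a complete regular local ring with algebraically closed residue field and fraction field $F$ of characteristic zero. Let $A$ be an abelian variety over $F$ with square-zero monodromy. There is an abelian variety $B$ over $F$, with good reduction in codimension one, such that $A$ extends to a semi-abelian scheme over $R$ if and only if $B$ extends to an abelian scheme over $R$.
\end{introtheorem}

As in \cite{FC,dJO}, we first extend $A$ over an alteration. The monodromy condition forces the toric rank to be constant on the closed fiber of the alteration. This allows us to glue the degeneration data of Mumford, Faltings and Chai along that fiber, to algebraize them, and to descend them to $F$.

In the setting of Theorem~\ref{t:A}, the monodromy condition comes from Abhyankar's lemma. For Theorem~\ref{t:B} we adapt the method of Abhyankar and Fulton for complements of nodal plane curves \cite{Fu}; compare the local theorem of L\^e and Saito over $\dC$ \cite{LS}. The method requires a connectedness theorem, and a ramified regular local ring has no diagonal to which the usual proofs could be applied. We obtain what we need from Andr\'e's theorem on big Cohen--Macaulay algebras \cite{An}.

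Finally, let $\cA_{g,n}$ be the moduli scheme of principally polarized abelian varieties with level $n\geq3$ structure, and let $\cA_{g,n}^*$ be its minimal compactification. Corollary~\ref{c:borel} gives the following integral version of Borel's extension theorem \cite{Bo}.

\begin{introcorollary}\label{c:D}
Let $S$ be a formally healthy regular scheme over $\dZ[1/n]$ and $D\subseteq S$ a normal crossings divisor. Every morphism $S\setminus D\to\cA_{g,n}$ extends to a morphism $S\to\cA_{g,n}^*$.
\end{introcorollary}

The paper is arranged as follows. Section~\ref{s:2} fixes terminology and states the results that we quote. Section~\ref{s:3} computes the local monodromy in the two situations above. In Section~\ref{s:4} we construct the uniformization data and prove Theorem~\ref{t:C}. Section~\ref{s:5} passes from complete local rings to regular schemes and contains the proofs of Theorems~\ref{t:A} and~\ref{t:B}. Section~\ref{s:6} treats the minimal compactification and closes with examples.

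\section{Conventions and background}\label{s:2}

\subsection{Semi-abelian models}

Let $S$ be a normal integral Noetherian scheme and $A$ a semi-abelian variety over its function field. A \emph{model} of $A$ is a semi-abelian scheme $G\to S$ with an identification of its generic fiber with $A$. It is an \emph{abelian model} if $G$ is an abelian scheme. We use the following facts.

\begin{enumerate}[label=(M\arabic*), leftmargin=3.2em]
\item\label{M1} Homomorphisms between generic fibers extend uniquely to models \cite[Prop.\ I.2.7]{FC}. Hence models are unique up to unique isomorphism, and they glue. More generally, a model has a N\'eron mapping property for pointed morphisms \cite[Prop.\ 5.3]{KW}.
\item\label{M2} The toric rank of the fibers of a semi-abelian scheme, over any base, is upper semicontinuous. If it is constant, the semi-abelian scheme is canonically an extension of an abelian scheme by a torus \cite[\S I.2, Cor.\ I.2.11]{FC}.
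\item\label{M3} A model over $\cO_{S,s}$ spreads out to a model over a neighborhood of $s$ \cite[Lem.\ 5.2]{KW}.
\item\label{M4} If $A$ is an abelian variety, a line bundle on a model $G$ which is symmetric and ample on $A$ is relatively ample \cite[Thm.\ XI.1.13]{Ra}.
\item\label{M5} If $A$ is an abelian variety, there is a proper surjective generically finite morphism $S'\to S$, with $S'$ integral, such that the pullback of $A$ extends to a semi-abelian scheme over $S'$. This is Gabber's lemma \cite[Thm.\ 1.6]{De}.
\end{enumerate}

Over a discrete valuation ring in which $\ell$ is invertible, an abelian variety has good reduction if and only if inertia acts trivially on $V_\ell A=T_\ell A\otimes\dQ_\ell$. It has semi-abelian reduction if and only if inertia acts unipotently, and then $(\sigma-1)^2=0$ for all $\sigma$ in the inertia group \cite[Exp.\ IX, 2.2.9, 3.5, 3.8]{SGA7}. We will often use that a unipotent automorphism of finite order of a $\dQ_\ell$-vector space is trivial.

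\subsection{Healthy rings}

\begin{convention}
Regular base schemes and regular local base rings are Noetherian and integral, and their function field $F$ has characteristic zero. When we work over a local ring, $\ell$ is a fixed prime which is invertible in it.
\end{convention}

A local ring is \emph{strict} if it is Noetherian and complete with algebraically closed residue field. A \emph{strict completion} of a regular local ring $O$ is a flat local homomorphism $O\to R$, where $R$ is strict, $\fm_R=\fm_OR$, and the residue field extension is algebraic. Then $R$ is regular of the same dimension as $O$.

\begin{definition}\label{d:healthy}
A strict regular local ring $R$ is \emph{healthy} if every abelian variety over $\Frac R$ with good reduction at all primes of height one has an abelian model over $R$. A regular scheme is \emph{formally healthy} if each of its local rings has a healthy strict completion.
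\end{definition}

The word is taken from \cite[Def.\ 1]{VZ}. The condition is empty in dimension at most one. For a regular local ring $O$ of dimension $d$ whose residue field $k$ has characteristic $p>0$, consider the following condition of \cite{GV}, in which $C(k)$ is a Cohen ring:
\begin{equation}\label{eq:natural}\tag{$\natural$}
\widehat O\cong C(k)[[x_1,\dots,x_d]]/(h),\qquad h\notin(p,x_1^p,\dots,x_d^p)+(x_1,\dots,x_d)^{2p-2}.
\end{equation}
It holds in the mixed characteristic cases listed in the introduction.

\begin{theorem}[\cite{Gr,VZ,GV}]\label{t:VZ}
A regular local ring which contains $\dQ$ or satisfies \eqref{eq:natural} has a healthy strict completion.
\end{theorem}
\begin{proof}
Choose a strict completion $R$ with the same property; in the second case take $R=W(\overline k)[[x_1,\dots,x_d]]/(h)$. Let $A$ have good reduction in codimension one, and suppose that $\fp$ is a generic point of the complement of its locus of good reduction. Then $\dim R_\fp\geq2$. Moreover $R_\fp$ contains $\dQ$ or satisfies \eqref{eq:natural}, as this condition is stable under generization \cite[\S\S1, 3]{GV}. Every abelian scheme on the punctured spectrum of such a ring extends. This is \cite[Cor.\ 4.5]{Gr} in the first case. In the second it is \cite[Thm.\ 3]{VZ}, whose hypothesis is equivalent to \eqref{eq:natural} by \cite[\S1]{GV}. We have reached a contradiction.
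\end{proof}

\subsection{Degeneration data}

Let $\Lambda$ be the completion of an excellent normal domain along a nonempty connected closed subset, and let $I\subseteq\Lambda$ be the radical ideal of that subset. Then $\Lambda$ is a normal domain. A \emph{degeneration datum} over $\Lambda$ consists of
\begin{enumerate}
\item a polarized abelian scheme $(\cB,\mu)$ over $\Lambda$, with Poincar\'e bundle $\cP$;
\item a finitely generated free abelian group $X$ and a subgroup $Y\subseteq X$ of finite index;
\item homomorphisms $c\colon X\to\cB^\vee(\Lambda)$ and $c^t\colon Y\to\cB(\Lambda)$ with $\mu\circ c^t=c|_Y$;
\item nonzero rational sections $\tau(y,x)$ of the line bundles $\cL_{y,x}=(c^t(y),c(x))^*\cP^{-1}$, for $y\in Y$ and $x\in X$, which are bimultiplicative, and symmetric on $Y\times Y$.
\end{enumerate}
It is subject to the \emph{positivity condition}: for $y\neq0$, the section $\tau(y,y)$ is regular and vanishes modulo $I$.

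\begin{theorem}[{\cite[Ch.\ II, III, Cor.\ III.7.2]{FC}, \cite[Thm.\ 4.4.16]{La}}]\label{t:FC}
The groupoid of degeneration data over $\Lambda$ is equivalent to the groupoid of pairs $(G,\lambda)$, where $G$ is a semi-abelian scheme over $\Lambda$ whose generic fiber is an abelian variety with polarization $\lambda$, and $G_{\Lambda/I}$ is an extension of an abelian scheme by a split torus.

The formal completion of $G$ is that of the extension of $\cB$ by $\Hom(X,\mathbb G_m)$ defined by $c$. The equivalence commutes with base change along injective homomorphisms $\Lambda\to\Lambda'$ with $\sqrt{I\Lambda'}=I'$.
\end{theorem}

\section{Local monodromy}\label{s:3}

\subsection{Square-zero monodromy}

\begin{definition}
A semi-abelian variety $A$ over a field $K$ has \emph{square-zero monodromy} if $(\sigma-1)(\sigma'-1)=0$ on $T_\ell A$ for all $\sigma,\sigma'\in\Gal(K^{\mathrm{sep}}/K)$.
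\end{definition}

In this case $\sigma\mapsto\sigma-1$ is additive, so the Galois group acts through an abelian group of unipotent elements. The identity
\[
\sigma\sigma'-1=(\sigma-1)+(\sigma'-1)+(\sigma-1)(\sigma'-1)
\]
shows that it suffices to test the condition on a set of topological generators of the image of the Galois group.

Let $O$ be a strictly henselian normal Noetherian local domain with fraction field $K$ and residue field $k$, and let $G$ be a model of an abelian variety $A$. Since $G[\ell^m]$ is \'etale and separated, we have $G[\ell^m](k)=G[\ell^m](O)\subseteq A(K)$. So the Tate modules of $G_k$ and of its maximal torus define Galois-fixed subspaces $V^t\subseteq V^f\subseteq V_\ell A$.

\begin{lemma}\label{l:necessary}
In this situation $V^t=\sum_\sigma(\sigma-1)V_\ell A$, where $\sigma$ runs through $\Gal(K^{\mathrm{sep}}/K)$. In particular $A$ has square-zero monodromy.
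\end{lemma}
\begin{proof}
We may assume that $O$ is not a field. Put $V=V_\ell A$. A polarization gives a perfect pairing on $V$, which is Galois invariant because $O$ contains the $\ell$-power roots of unity. Choose a discrete valuation ring of $K$ dominating $O$, with inertia group $I$. The pullback of $G$ is the identity component of the N\'eron model. Hence $V^I=V^f$, and $(V^f)^\perp=V^t$ by Grothendieck's orthogonality theorem \cite[Exp.\ IX, 2.2.5, 2.4, 3.5]{SGA7}. As $V^f$ is fixed by the whole Galois group, it is the space of Galois invariants. Its orthogonal complement is therefore $\sum_\sigma(\sigma-1)V$.
\end{proof}

\begin{proposition}\label{p:nc}
Let $R$ be a strict regular local ring and let $t_1,\dots,t_r$ be part of a regular system of parameters. Let $A$ be an abelian variety over $F$ with semi-abelian reduction at the primes $(t_i)$ and good reduction at all other primes of height one. Then $A$ has square-zero monodromy.
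\end{proposition}
\begin{proof}
By Zariski--Nagata purity, $T_\ell A$ is unramified over $R[1/t_1\cdots t_r]$. The inertia group at $(t_i)$ acts unipotently, hence through a pro-$\ell$ group. By Abhyankar's lemma \cite[Exp.\ XIII, 5.3]{SGA1}, the Galois action factors through the group $\dZ_\ell(1)^r$ of the extension obtained by adjoining all $\ell$-power roots of the $t_i$. Fix a generator of $\dZ_\ell(1)$, and let $\sigma_i=1+N_i$ be its action through the $i$-th factor. The $N_i$ commute and satisfy $N_i^2=0$.

For $i\neq j$, let $v$ be the order of vanishing along $(t_i,t_j)$. It takes the value $1$ on $t_i$ and $t_j$, and $0$ on the other parameters. So the image of its inertia group is topologically generated by $\sigma_i\sigma_j$, which is unipotent. Thus $A$ has semi-abelian reduction at $v$, and
\[
0=(\sigma_i\sigma_j-1)^2=(N_i+N_j+N_iN_j)^2=2N_iN_j.\qedhere
\]
\end{proof}

\subsection{Punctured spectra of local rings of dimension at least three}

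We need a connectedness statement of the type proved by Grothendieck, Fulton--Hansen and Faltings. The use of big Cohen--Macaulay algebras for such statements goes back to Hochster and Huneke \cite{HH}.

\begin{lemma}\label{l:connected}
Let $R$ be a strict regular local ring and $R\subseteq R_1$ a finite extension of domains. Let $R_2$ be a finite $R$-algebra which is a normal domain of dimension at least two. Then the punctured spectrum of $R_1\otimes_RR_2$ is connected.
\end{lemma}
\begin{proof}
Let $\fm$ and $k$ be the maximal ideal and the residue field of $R$. The rings $R_1$, $R_2$ and $R_1\otimes_RR_2$ are local with residue field $k$. By \cite[Thms.\ 0.7.1, 0.7.2]{An}, every finite extension of a regular ring admits an algebra which is faithfully flat over the regular ring. Let $C$ be such an $R_1$-algebra. After localizing at a prime above $\fm$, we may assume that $C$ is local.

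We claim that $\Spec C\to\Spec R_1$ is surjective. Let $E$ be the injective hull of $k$ over $R$. Then $C\otimes_RE\neq0$, and since $R$ is complete,
\[
0\neq\Hom_R(C\otimes_RE,E)=\Hom_R(C,R)=\Hom_{R_1}\bigl(C,\Hom_R(R_1,R)\bigr).
\]
So $C$ surjects onto a nonzero, finitely generated, torsion-free $R_1$-module. Such a module has nonzero fiber at every prime of $R_1$, and hence so does $C$. This proves the claim.

The ring $C\otimes_RR_2$ is finite over $C$, and its closed fiber is a single point. It is therefore local. Let $U_2$ be the punctured spectrum of $R_2$. By normality and flat base change,
\[
H^0(U_2\times_{\Spec R}\Spec C,\cO)=C\otimes_RH^0(U_2,\cO)=C\otimes_RR_2 .
\]
Hence $U_2\times_{\Spec R}\Spec C$ is connected. By the claim it surjects onto $U_2\times_{\Spec R}\Spec R_1$, which is the punctured spectrum in question.
\end{proof}

\begin{proposition}\label{p:dim3}
Let $R$ be a strict regular local ring of dimension at least three, and let $A$ be an abelian variety over $F$ which has a model over the punctured spectrum of $R$. Then $A$ has square-zero monodromy.
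\end{proposition}
\begin{proof}
Fix $m\geq1$. Let $R_1$ be the normalization of $R$ in $F(A[\ell^m])$, and let $\Delta$ be the Galois group, viewed as a group of automorphisms of $A[\ell^m](\overline F)$. For $u\in\Spec R_1$ let $I_u\subseteq\Delta$ be the inertia group. It increases under specialization of $u$. If $u$ is not the closed point, we apply Lemma~\ref{l:necessary} to the strict henselization of $R$ at the image of $u$ and find
\begin{equation}\label{eq:inertia}
(\sigma-1)(\sigma'-1)=0\quad\text{for all }\sigma,\sigma'\in I_u .
\end{equation}
In particular $I_u$ is abelian.

Let $\fp\subseteq R$ be a prime of height one. We claim that all primes $\fq\subseteq R_1$ above $\fp$ have the same inertia group. Let $R_2$ be the normalization of $R/\fp$, and let $U$ be the punctured spectrum of $R_1\otimes_RR_2$. The primes $\fq$ are the points of $U$ above the generic point of $\Spec R_2$. The group $\Delta$ acts transitively on the fibers of every base change of $\Spec R_1\to\Spec R$. As the closure of each $\fq$ surjects onto the punctured spectrum of $R_2$, these closures cover $U$. By Lemma~\ref{l:connected}, it suffices to prove $I_\fq=I_{\fq'}$ when the closures of $\fq$ and $\fq'$ meet at a point $w\in U$.

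Let $u\in\Spec R_1$ be the image of $w$, and let $O$ be the strict henselization of $R_2$ at the image of $w$. Since $R_2$ is normal, $O$ is a domain, and its generic point $\xi$ is its only point above the generic point of $\Spec R_2$. The scheme $\Spec(R_1\otimes_RO)$ is a disjoint union of local schemes. Let $U'$ be one whose closed point lies above $w$. Its stabilizer in $\Delta$ is $I_u$. By flatness, $\fq$ and $\fq'$ lift to points of $U'$. Both lifts lie above $\xi$, so some $\sigma\in\Delta$ carries the first to the second. This element preserves $U'$, so it lies in $I_u$. As $I_u$ is abelian and contains $I_\fq$, we get $I_{\fq'}=\sigma I_\fq\sigma^{-1}=I_\fq$. This proves the claim, and we write $I_\fp$ for the common inertia group.

Any two primes $\fp,\fp'$ of height one are contained in a prime of height at most two, which is not maximal. If $u$ lies above that prime, then $I_\fp$ and $I_{\fp'}$ are contained in $I_u$, by going down and the claim. Hence \eqref{eq:inertia} holds for all $\sigma\in I_\fp$ and $\sigma'\in I_{\fp'}$. Finally, the groups $I_\fp$ generate $\Delta$, by Zariski--Nagata purity and because $R$ is strictly henselian. So \eqref{eq:inertia} holds on all of $\Delta$. Since $m$ was arbitrary, the proposition follows.
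\end{proof}

\section{Uniformization over strict regular local rings}\label{s:4}

Throughout this section, $R$ is a strict regular local ring of positive dimension, with maximal ideal $\fm$ and residue field $k$. We fix an abelian variety $A$ over $F$ with square-zero monodromy, and a polarization $\lambda$ of $A$.

\subsection{The closed fiber of an alteration}

By \ref{M5} and Chow's lemma, $A$ acquires a model over an integral, projective, generically finite $R$-scheme. Let $F'/F$ be a finite Galois extension containing its function field, with group $\Gamma$. The $\Gamma$-conjugates of the resulting $F'$-point define an $F'$-point of the $\Gamma$-fold fiber product over $R$. Let $S'$ be the normalization in $F'$ of its closure.

Then $S'$ is a normal projective $R$-scheme with function field $F'$ and an action of $\Gamma$, and $A_{F'}$ has a model $G'$ over $S'$. By \ref{M1}, the semilinear action of $\Gamma$ on $A_{F'}$ extends to $G'$. We put $S'_n=S'\otimes_RR/\fm^{n+1}$ and $Z=S'_0$. The ring $H^0(S',\cO)$ is a domain which is finite over $R$, so it is local. Hence $Z$ is connected.

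\begin{lemma}\label{l:rank}
The toric rank of $G'$ is constant on $Z$.
\end{lemma}
\begin{proof}
Every fiber $G'_z$ has square-zero monodromy. Indeed, lifting torsion points to the strict henselization at $z$ embeds $T_\ell G'_z$ into $T_\ell A$. This embedding is equivariant for a decomposition group at $z$, and that group surjects onto the absolute Galois group of $\kappa(z)$.

Any two closed points of $Z$ are joined by a chain of integral curves. In view of \ref{M2}, it suffices to show that the toric rank is constant on the normalization $C$ of such a curve. Let $K=k(C)$, and write $G'_K$ as an extension of an abelian variety $Q$ by a torus $T$. The Galois action on the characters of $T$ is finite and unipotent, so $T$ is split.

Let $Q_1$ be a simple isogeny factor of $Q$. It has square-zero monodromy, so $T_\ell Q_1$ contains a nonzero invariant vector, and $Q_1(K)$ has infinite torsion. By the Lang--N\'eron theorem \cite{Co}, an abelian variety with trivial $K/k$-trace has a finitely generated group of $K$-points. So $Q_1$ has nonzero trace. Being simple, it is a quotient of a constant abelian variety. It follows that $Q$ has an abelian model $\mathcal Q$ over $C$.

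The extension $G'_K$ is classified by a tuple of points of $Q^\vee(K)=\mathcal Q^\vee(C)$. It therefore has a model which is an extension of $\mathcal Q$ by a split torus. By \ref{M1} this model is $G'_C$.
\end{proof}

Let $r$ be this toric rank. By \ref{M2} we obtain compatible exact sequences
\[
0\longrightarrow T_n\longrightarrow G'_{S'_n}\longrightarrow\cB_n\longrightarrow0,
\]
where $T_n$ is a torus of rank $r$ and $\cB_n$ is an abelian scheme over $S'_n$. The group schemes $T_n[\ell^m]\subseteq G'_{S'_n}[\ell^m]$ are finite \'etale. They come from unique finite \'etale group schemes $H^t_m\subseteq H^f_m$ over $S'$ \cite[Exp.\ X, 2.1]{SGA1}.

By Grothendieck's existence theorem \cite[5.4.1]{EGA}, the inclusions into $G'_{S'_n}$ come from a homomorphism $H^f_m\to G'[\ell^m]$. Its kernel is open and closed in $H^f_m$ and trivial over $Z$, hence trivial. All of this is compatible with $\Gamma$. Thus the generic fibers of $H^t_m$ and $H^f_m$ descend to subgroup schemes of $A[\ell^m]$.

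\begin{lemma}\label{l:split}
The tori $T_n$ are split, and $\Gamma$ acts trivially on their character group $X$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{l:necessary} to the strict henselization of $S'$ at a point of $Z$. It shows that $\varprojlim_mH^t_m(\overline F)$ is contained in $\sum_\sigma(\sigma-1)V_\ell A$, where $\sigma$ runs through $\Gal(\overline F/F)$. Since $A$ has square-zero monodromy, this space is fixed by $\Gal(\overline F/F)$. So $H^t_m(\overline F)\subseteq A(F)$ for all $m$. As $S'$ is normal, $H^t_m$ is constant, and $\Gamma$ acts trivially on its sections.

The character sheaf $X$ of $T_0$ corresponds to a representation in $\mathrm{GL}_r(\dZ)$ of the enlarged fundamental group of $Z$ \cite[Exp.\ X, \S7]{SGA3}. The sheaf $X/\ell^mX$ is the Cartier dual of $H^t_m|_Z$, and $R$ contains the $\ell^m$-th roots of unity. So the representation is trivial modulo every power of $\ell$, and hence trivial. The same reasoning applies to the action of $\Gamma$.
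\end{proof}

\subsection{Algebraization and descent of the degeneration data}

Call an affine open $U\subseteq S'$ \emph{small} if $U\cap Z$ is nonempty and connected. The sets $U\cap Z$ form a basis of the topology of $Z$. For small $U$, let $\Lambda_U$ be the $\fm$-adic completion of $\cO(U)$. By Lemmas~\ref{l:rank} and~\ref{l:split}, Theorem~\ref{t:FC} applies to $(G'_{\Lambda_U},\lambda)$ and gives a degeneration datum
\[
\delta_U=(\cB_U,\mu_U,X,Y,c_U,c^t_U,\tau_U).
\]
These data are compatible with shrinking $U$ and with the action of $\Gamma$. In particular the subgroup $Y\subseteq X$ does not depend on $U$, because $Z$ is connected.

\begin{proposition}\label{p:algebraize}
There are a polarized abelian scheme $(\cB',\mu')$ over $S'$, homomorphisms $c'\colon X\to\cB'^\vee(S')$ and $c'^t\colon Y\to\cB'(S')$, and rational sections $\tau'(y,x)$ of the associated line bundles $\cL'_{y,x}$ on $S'$, with the following properties.
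\begin{enumerate}
\item Their pullback to $\Lambda_U$ is $\delta_U$ for every small $U$.
\item For $y\neq0$, the section $\tau'(y,y)$ is regular on $S'$ and vanishes at every point of $Z$.
\item Their generic fibers descend to data $(B,\mu,c,c^t,\tau)$ over $F$, and $V_\ell B$ is a subquotient of $V_\ell A$ as a representation of $\Gal(\overline F/F)$.
\end{enumerate}
\end{proposition}
\begin{proof}
The $\mu_U$ glue to compatible polarizations $\mu_n$ of the $\cB_n$. Pulling back the Poincar\'e bundles along $(\mathrm{id},\mu_n)$ gives compatible relatively ample line bundles. As $S'$ is projective over $R$, Grothendieck's existence theorem \cite[5.4.1, 5.4.5]{EGA} algebraizes $(\cB_n,\mu_n)_n$ to a polarized abelian scheme $(\cB',\mu')$ over $S'$. In the same way the sections $c_U(x)$ and $c^t_U(y)$ glue and algebraize. The pullbacks of these objects to $\Lambda_U$ have the same formal completions as $\cB_U$, $\mu_U$, $c_U$ and $c^t_U$, and so they agree with them.

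By the theorem on formal functions, compatible regular sections over the rings $\Lambda_U$ of a line bundle on $S'$ come from a unique section over $S'$. By positivity this applies to the $\tau_U(y,y)$. We obtain sections $\tau'(y,y)$ satisfying (2).

For general $(y,x)$ we have to bound the poles. Let $N=[X:Y]$ and $y'=Nx\in Y$. By bimultiplicativity and symmetry,
\[
\tau_U(y,x)^{2N}=\tau_U(y+y',y+y')\,\tau_U(y,y)^{-1}\,\tau_U(y',y')^{-1},
\]
where the line bundles are identified by canonical isomorphisms defined over $S'$. So the sections $\tau_U(y,x)^{2N}$ come from a single rational section $\theta$ on $S'$. Since $S'$ is proper and generically finite over $R$, there is a nonzero $f\in R$ such that $f\theta$ is regular. Then $(f\tau_U(y,x))^{2N}$ is regular, and so is $f\tau_U(y,x)$, because $\Lambda_U$ is normal. These sections come from a section over $S'$, and dividing it by $f$ gives $\tau'(y,x)$. This proves (1). The identities required of $\tau'$ hold because they hold over $\Frac\Lambda_U\supseteq F'$.

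The action of $\Gamma$ on $(G',\lambda)$ induces an action on the collection of the $\delta_U$. By uniqueness of algebraization, it induces a semilinear action on the data just constructed. It is trivial on $X$ and $Y$ by Lemma~\ref{l:split}. Galois descent now yields $(B,\mu,c,c^t,\tau)$. The finite \'etale group schemes $\cB'[\ell^m]$ and $H^f_m/H^t_m$ are $\Gamma$-equivariantly isomorphic over $Z$, hence over $S'$. So $B[\ell^m]$ is a subquotient of $A[\ell^m]$ over $F$, compatibly in $m$.
\end{proof}

We can now prove Theorem~\ref{t:C}.

\begin{theorem}\label{t:local}
The abelian variety $B$ has the following properties.
\begin{enumerate}
\item It has good reduction at every prime of height one.
\item If the reduction of $A$ at some prime of height one has toric rank $t$, then $\dim B\leq\dim A-t$.
\item $A$ has a model over $R$ if and only if $B$ has an abelian model over $R$.
\end{enumerate}
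In particular, over a healthy ring an abelian variety has a model if and only if it has square-zero monodromy.
\end{theorem}
\begin{proof}
Let $\fp$ be a prime of height one. A discrete valuation ring of $F'$ above $R_\fp$ has a center on $S'$. Hence $B$ has potentially good reduction at $\fp$, and the inertia group acts on $V_\ell B$ through a finite group. It also acts unipotently, by Proposition~\ref{p:algebraize}(3). So it acts trivially, which proves (1). The center specializes to a point of $Z$, so $t\leq r$ by \ref{M2}. As $\dim B=\dim A-r$, we get (2).

Suppose that $A$ has a model $G$ over $R$. Then $G'=G_{S'}$ by \ref{M1}. So the $\delta_U$, together with the action of $\Gamma$, are obtained by base change from the degeneration datum of $(G,\lambda)$. The abelian scheme in that datum is a model of $B$.

Conversely, let $\cB$ be an abelian model of $B$. By \ref{M1} we have $\cB_{S'}=\cB'$, and $\mu$ extends to $\cB$. The extension is a polarization, as its pullback to $S'$ is one. Since $R$ is regular, rational sections of abelian schemes over $R$ are regular \cite[\S8.4, Cor.\ 6]{BLR}. So $c$ and $c^t$ take values in $\cB^\vee(R)$ and $\cB(R)$.

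For $y\neq0$, the rational section $\tau(y,y)$ of $\cL_{y,y}$ becomes regular on $S'$ and vanishes on $Z$. As $R$ is normal and $S'\to\Spec R$ is proper and surjective, $\tau(y,y)$ is regular and vanishes modulo $\fm$. Thus $(\cB,\mu,X,Y,c,c^t,\tau)$ is a degeneration datum over $R$. Let $G$ be the semi-abelian scheme over $R$ attached to it by Theorem~\ref{t:FC}.

It remains to identify $G_F$ with $A$. For small $U$, the base change of our datum to $\Lambda_U$ is $\delta_U$, so $G_{\Lambda_U}\cong G'_{\Lambda_U}$. Hence $G_F$ and $A$ become isomorphic over an extension field of $F$, and therefore over $\overline F$. The group $\Gal(\overline F/F)$ acts through a finite quotient on the lattice
\[
\Hom(G_{\overline F},A_{\overline F})\subseteq\Hom(V_\ell G_F,V_\ell A).
\]
Each of its elements acts unipotently on the right-hand side, by our assumption on $A$ and by Lemma~\ref{l:necessary} for $G$. So the action on the lattice is trivial, and the isomorphism is defined over $F$. This proves (3).

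The last assertion follows from (1), (3) and Lemma~\ref{l:necessary}.
\end{proof}

\section{From strict completions to regular schemes}\label{s:5}

The following descent statement makes excellence assumptions unnecessary.

\begin{lemma}\label{l:descent}
Let $O$ be a regular local ring of dimension at least two, with punctured spectrum $U$ and strict completion $R$. Let $A$ be an abelian variety over $\Frac O$. If $A$ has a model over $U$ and $A_{\Frac R}$ has a model over $R$, then $A$ has a model over $O$.
\end{lemma}
\begin{proof}
Let $G$ and $\widetilde G$ be the two models. They agree over $U_R$, the punctured spectrum of $R$. Since $G$ is regular, a symmetric ample line bundle on $A$ extends to a line bundle $L$ on $G$. Its pullback extends to a line bundle $\widetilde L$ on the regular scheme $\widetilde G$, which is ample by \ref{M4}. The closed fiber of $\widetilde G$ has codimension at least two, so
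\[
H^0(\widetilde G,\widetilde L^{\otimes n})=H^0(G,L^{\otimes n})\otimes_OR .
\]
Put $P=\Proj\bigoplus_{n\geq0}H^0(G,L^{\otimes n})$. By ampleness, the canonical map $\widetilde G\to P_R$ is an open immersion. Over $U_R$ it is the base change of the canonical map $G\to P$.

Suppose that the open set $\widetilde G\subseteq P_R$ is a union of fibers of $P_R\to P$. As this map is faithfully flat and quasi-compact, $\widetilde G=\Omega_R$ for an open $\Omega\subseteq P$. By descent, $\Omega$ is smooth, separated and of finite type over $O$, and $\Omega_U=G$. The multiplication, inverse and unit of $\widetilde G$ descend to $\Omega$. Indeed, their two pullbacks to $R\otimes_OR$ agree above the generic point of $\Spec O$, and hence everywhere, by flatness and separatedness. So $\Omega$ is a model of $A$.

The supposition holds above $U$, and it remains to check it above the closed point. If $O$ is strictly henselian, then $P_R\to P$ is bijective on closed fibers, and we are done. In general, $R$ is also a strict completion of the strict henselization $O^{\mathrm{sh}}$, so we obtain a model over $O^{\mathrm{sh}}$. We repeat the argument with $O^{\mathrm{sh}}$ in place of $R$. By \ref{M1}, the resulting open subset of $P_{O^{\mathrm{sh}}}$ is stable under the automorphisms of $O^{\mathrm{sh}}$ over $O$. Its closed fiber is therefore stable under the absolute Galois group of the residue field of $O$, and is a union of fibers as required.
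\end{proof}

\begin{proposition}\label{p:global}
Let $S$ be formally healthy, and let $A$ be an abelian variety over $F$ with semi-abelian reduction at all points of codimension one. Assume the following for every $s\in S$ of codimension at least two: if $A$ has a model over the punctured spectrum of $\cO_{S,s}$, then $A$ has square-zero monodromy over the fraction field of every strict completion of $\cO_{S,s}$. Then $A$ has a model over $S$.
\end{proposition}
\begin{proof}
By \ref{M1} there is a largest open $U\subseteq S$ over which $A$ has a model. By \ref{M3} it contains all points of codimension at most one. Suppose that $s$ is a generic point of $S\setminus U$. Then $A$ has a model over the punctured spectrum of $\cO_{S,s}$. By the assumption and Theorem~\ref{t:local}, it acquires a model over a healthy strict completion of $\cO_{S,s}$. Lemma~\ref{l:descent} and \ref{M3} give $s\in U$, a contradiction.
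\end{proof}

\begin{theorem}\label{t:nc}
Let $S$ be a regular scheme and $D\subseteq S$ a normal crossings divisor. Consider the statement:
\begin{itemize}
\item[$(*)$] Every abelian variety over $F$ with good reduction at the codimension one points outside $D$ and semi-abelian reduction at the generic points of $D$ has a model over $S$ which is abelian over $S\setminus D$.
\end{itemize}
If $S$ is formally healthy, then $(*)$ holds. If $S=\Spec R$ with $R$ strict, then $(*)$ holds if and only if $R$ is healthy.
\end{theorem}
\begin{proof}
Let $A$ be as in $(*)$, and let $R$ be a strict completion of a local ring of $S$. The pullback of $D$ to $R$ is defined by a product $t_1\cdots t_r$ of members of a regular system of parameters. By flatness, the primes of height one in $R$ lie above points of codimension at most one in $S$. So Proposition~\ref{p:nc} applies to $A_{\Frac R}$. A model now exists by Proposition~\ref{p:global} if $S$ is formally healthy, and by Theorem~\ref{t:local} if $S$ is the spectrum of a healthy ring.

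At a point outside $D$, the monodromy over the strict henselization is trivial by Zariski--Nagata purity. By Lemma~\ref{l:necessary} the toric rank there is zero. So the model is abelian over $S\setminus D$.

Conversely, let $R$ be strict, assume $(*)$, and let $A$ have good reduction at all primes of height one. Then $A$ has a model. The argument just given shows that its toric rank is zero everywhere. Hence $R$ is healthy.
\end{proof}

\begin{theorem}\label{t:codim3}
Let $S$ be formally healthy. An abelian variety $A$ over $F$ has a model over $S$ if and only if it has a model over $\cO_{S,s}$ for every point $s$ of codimension at most two.
\end{theorem}
\begin{proof}
The condition is clearly necessary. For the converse we verify the assumption of Proposition~\ref{p:global}. At points of codimension two it holds by Lemma~\ref{l:necessary}. At points of larger codimension it holds by Proposition~\ref{p:dim3}.
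\end{proof}

Together with \ref{M1}, these two results give Theorems~\ref{t:A} and~\ref{t:B}.

\section{Minimal compactifications and examples}\label{s:6}

\subsection{Extending maps to the minimal compactification}

Let $n\geq3$. We recall from \cite[Thms.\ IV.6.7, V.2.5]{FC} that $\cA_{g,n}$ has a toroidal compactification $\overline\cA_{g,n}$. It is proper over $\dZ[1/n]$, and the universal abelian scheme extends to a semi-abelian scheme over it. Let $\omega$ be the Hodge line bundle of this extension. For suitable $a\geq1$ there are generating sections $s_0,\dots,s_N$ of $\omega^{\otimes a}$ such that the induced map to $\dP^N$ is the composite of $\overline\cA_{g,n}\to\cA^*_{g,n}$ and a closed immersion.

\begin{corollary}\label{c:borel}
Let $S$ be a formally healthy regular scheme over a $\dZ[1/n]$-algebra $\Lambda$, and let $D\subseteq S$ be a normal crossings divisor. Let $M^*$ be a scheme which is finite over $\cA^*_{g,n}\otimes\Lambda$, and let $M\subseteq M^*$ be the preimage of $\cA_{g,n}$. Then every $\Lambda$-morphism $S\setminus D\to M$ extends uniquely to a morphism $S\to M^*$.
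\end{corollary}
\begin{proof}
Pull back the universal abelian scheme to $S\setminus D$. Its $n$-torsion is constant, so it has semi-abelian reduction at the generic points of $D$ by Raynaud's criterion \cite[Exp.\ IX, 4.7]{SGA7}. By Theorem~\ref{t:nc} it extends to a semi-abelian scheme $G$ over $S$. The $s_i$ define rational sections of $\omega_G^{\otimes a}$.

Let $O$ be a discrete valuation ring of $F$ dominating a local ring of $S$. The moduli map extends to $\Spec O\to\overline\cA_{g,n}$, and the universal semi-abelian scheme pulls back to $G_O$ by \ref{M1}. So over $O$ the $s_i$ are regular and generate. Taking for $O$ the local rings at points of codimension one, we see that the $s_i$ are regular on $S$. Every non-generic point is dominated by some $O$, so they generate $\omega_G^{\otimes a}$ everywhere. They define a morphism $S\to\cA^*_{g,n}$ extending the moduli map.

The pullback of $M^*$ to $S$ is finite over $S$ and has a section over $S\setminus D$. This section extends uniquely because $S$ is normal.
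\end{proof}

The case $M^*=\cA^*_{g,n}$ is Corollary~\ref{c:D}. One may also take for $M^*$ the normalization of $\cA^*_{g,n}\otimes\dZ_{(p)}$ in a Shimura variety of Hodge type which is finite over $\cA_{g,n}\otimes\dQ$, where $p\nmid n$.

\subsection{Examples}

The first two examples show that the bounds on the ramification and on the codimension are optimal. The third shows that strong degeneration removes the condition on the ramification.

\begin{example}\label{e:ramification}
Let $O$ be a strict discrete valuation ring of mixed characteristic $(0,p)$ and absolute ramification index $e$. Put $R=O[[t]]$ and $D=V(t)$. If $e\leq p-1$, then statement $(*)$ of Theorem~\ref{t:nc} holds.

If $e\geq p$, there is an abelian scheme on the punctured spectrum of $R$ which does not extend \cite[Thm.\ 28]{VZ}. Let $A_0$ be its generic fiber, and let $E$ be the elliptic curve $y^2+xy=x^3+t$. Then $A_0\times E$ has good reduction outside $D$ and semi-abelian reduction of toric rank one along $D$. It has no model over $R$. Indeed, the projector onto $A_0$ would extend by \ref{M1} and split off a model of $A_0$. This model would be abelian by Lemma~\ref{l:necessary}, since the monodromy of $A_0$ is trivial.
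\end{example}

\begin{example}\label{e:cone}
Let $G$ be a semi-abelian scheme over $\dP^d_\dC$ with abelian generic fiber, and pull it back to $\dA^{d+1}_\dC\setminus\{0\}$. Suppose that the pullback extends over the origin. By \ref{M1}, this extension and $G$ have the same pullback to the blow-up of the origin. Restricting to the exceptional divisor, we find that $G$ is constant.

For $d=1$ there are non-constant $G$, such as the identity component of the N\'eron model of the Hesse pencil. So Theorem~\ref{t:B} fails in codimension two. For $d\geq2$, Theorem~\ref{t:B} shows that every such $G$ is a constant abelian scheme.
\end{example}

\begin{example}\label{e:surfaces}
Let $R$ be any strict regular local ring, and let $A$ be as in Proposition~\ref{p:nc} or Proposition~\ref{p:dim3}. Suppose that the reduction of $A$ at some prime of height one has toric rank at least $\dim A-1$. Then $A$ has a model over $R$.

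Indeed, $\dim B\leq1$ by Theorem~\ref{t:local}(2). If $B$ is an elliptic curve, then $B[\ell^2]$ is constant by Theorem~\ref{t:local}(1) and Zariski--Nagata purity. So $B$ defines an $F$-point of the affine modular curve of level $\ell^2$. This point is integral at all primes of height one, hence over $R$, and Theorem~\ref{t:local}(3) applies. In particular, over a strict regular local ring, the assertion of Faltings and Chai holds for every abelian surface which has bad reduction along at least one component of $D$.
\end{example}

\begin{thebibliography}{SGA7}

\bibitem[An]{An} Y. Andr\'e, \emph{La conjecture du facteur direct}, Publ. Math. IH\'ES 127 (2018), 71--93.

\bibitem[Bo]{Bo} A. Borel, \emph{Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}, J. Differential Geom. 6 (1972), 543--560.

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models}, Springer, 1990.

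\bibitem[Co]{Co} B. Conrad, \emph{Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem}, Enseign. Math. 52 (2006), 37--108.

\bibitem[De]{De} P. Deligne, \emph{Le lemme de Gabber}, Ast\'erisque 127 (1985), 131--150.

\bibitem[dJO]{dJO} A. J. de Jong, F. Oort, \emph{On extending families of curves}, J. Algebraic Geom. 6 (1997), 545--562.

\bibitem[EGA]{EGA} A. Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique III, premi\`ere partie}, Publ. Math. IH\'ES 11 (1961).

\bibitem[FC]{FC} G. Faltings, C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[Fu]{Fu} W. Fulton, \emph{On the fundamental group of the complement of a node curve}, Ann. of Math. 111 (1980), 407--409.

\bibitem[GV]{GV} O. Gabber, A. Vasiu, \emph{Purity for Barsotti--Tate groups in some mixed characteristic situations}, Algebr. Geom. 8 (2021); arXiv:1809.05141.

\bibitem[Ga]{Ga} F. Gatine, \emph{Pointwise to global good reduction problems}, arXiv:2610.36291.

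\bibitem[Gr]{Gr} A. Grothendieck, \emph{Un th\'eor\`eme sur les homomorphismes de sch\'emas ab\'eliens}, Invent. Math. 2 (1966), 59--78.

\bibitem[HH]{HH} M. Hochster, C. Huneke, \emph{Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. 135 (1992), 53--89.

\bibitem[KW]{KW} S. Kaib, A. Werner, \emph{Abeloid varieties over higher rank valued fields: Raynaud uniformization and N\'eron models}, arXiv:2610.01354.

\bibitem[La]{La} K.-W. Lan, \emph{Arithmetic compactifications of PEL-type Shimura varieties}, Princeton University Press, 2013.

\bibitem[LS]{LS} D. T. L\^e, K. Saito, \emph{The local $\pi_1$ of the complement of a hypersurface with normal crossings in codimension 1 is abelian}, Ark. Mat. 22 (1984), 1--24.

\bibitem[Ra]{Ra} M. Raynaud, \emph{Faisceaux amples sur les sch\'emas en groupes et les espaces homog\`enes}, Lecture Notes in Math. 119, Springer, 1970.

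\bibitem[SGA1]{SGA1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem[SGA3]{SGA3} M. Demazure, A. Grothendieck, \emph{Sch\'emas en groupes II}, Lecture Notes in Math. 152, Springer, 1970.

\bibitem[SGA7]{SGA7} A. Grothendieck, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique I}, Lecture Notes in Math. 288, Springer, 1972.

\bibitem[VZ]{VZ} A. Vasiu, T. Zink, \emph{Purity results for $p$-divisible groups and abelian schemes over regular bases of mixed characteristic}, Doc. Math. 15 (2010), 571--599.

\end{thebibliography}

\end{document}
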